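\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{df}[lma]{Definition}
\newtheorem{eg}[lma]{Example}
\newtheorem{nota}[lma]{Notation}
\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{defintro}[theoremintro]{Definition}
\newtheorem{thmintro}[theoremintro]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ca}{$C^*$-algebra}

\title{Stable rank of crossed products by finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

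\begin{document}

\begin{abstract}
We show that the crossed product of a simple \ca\ of stable rank one by an arbitrary action of a finite group has stable rank one. No assumption is made on nuclearity, comparison, projections or outerness. We also show by example that this fails for non-simple AF-algebras. Together, these results settle a question of Blackadar from 1990.

For general \ca s, we prove that a crossed product by a finite group raises the stable rank by at most one, regardless of the order of the group, and even if the action is only partial. The proofs combine the decomposition of partial actions due to Abadie, Gardella and Geffen with a method for perturbing elements one left ideal at a time.
\end{abstract}

\maketitle

\section{Introduction}

The stable rank $\sr(A)$ of a \ca\ $A$ was introduced by Rieffel \cite{Rie83} as a noncommutative dimension suited to cancellation problems in $K$-theory. Its lowest value is the most useful one. A unital \ca\ has stable rank one when its invertible elements are dense, and this implies, among other things, cancellation of projections. It is therefore a basic problem to decide which constructions preserve stable rank one. In his work on symmetries of the CAR algebra, Blackadar gave a non-simple example showing that crossed products by $\Z_2$ need not do so. He asked whether the crossed product of an AF-algebra by a finite group always has stable rank one \cite[Question~8.2.3]{Bla90}. Later work has concentrated on the simple case, where the natural problem is broader: does $A\rtimes G$ have stable rank one whenever $G$ is finite and $A$ is \emph{any} simple \ca\ of stable rank one?

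To our knowledge, the best general estimate is the inequality
\[\sr(A\rtimes G)\leq \sr(A)+|G|-1\]
of Jeong, Osaka, Phillips and Teruya \cite[Theorem~2.4]{JOPT}. For cyclic groups, the bound $\sr(A)+1$ follows from Rieffel's theorem on crossed products by $\Z$ \cite[Theorem~7.1]{Rie83}. If $A$ is simple and unital, has stable rank one, and every nonzero hereditary subalgebra of it contains a nonzero projection, then $A\rtimes G$ has stable rank at most two \cite{OT} and has cancellation \cite{JOPT}.

Stable rank one itself has been obtained under further hypotheses. One may assume that the action has a Rokhlin-type property \cite{OP,Arc}. Alternatively, one may show that the crossed product is $\mathcal Z$-stable and apply R{\o}rdam's theorem \cite{Ror04}; see for example \cite{MS}. The second route is very effective for regular nuclear algebras, all the more so after the recent work on the Toms--Winter conjecture \cite{OAI}, and we claim no novelty in the cases it covers. It does not reach Villadsen's algebras of stable rank one \cite{Vil}, or the reduced group \ca s of \cite{DHR}.

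To illustrate our approach, let $G=\Z_2$. An element $a_0+a_1u$ of the crossed product is the product of the row $(a_0,a_1)$ and the column $(1,u)^t$. The estimate in \cite{JOPT} is proved by perturbing such rows of coefficients over $A$, and this costs one additional coordinate for each nontrivial group element. Suppose, however, that our element lies in a left ideal generated by a ``small'' positive element of $A$. Then its coefficients are small as well, and they can be stored side by side in a prescribed hereditary subalgebra of $A$, at almost no cost. This argument requires the irreducible representations of $A$ to be large, so for a general $A$ one must first separate the system into parts of different types.

For this we use the idea of Abadie, Gardella and Geffen \cite{AGG}. Given a partial action $((A_g)_{g\in G},(\alpha_g)_{g\in G})$ of a finite group, they choose a largest subset $\tau\subseteq G$ for which $A_\tau=\bigcap_{g\in\tau}A_g$ is nonzero. The invariant ideal generated by $A_\tau$ has as crossed product a matrix algebra over $A_\tau\rtimes H_\tau$, where $H_\tau$ is the stabilizer of $\tau$. Passing to the quotient and repeating, one writes the system as an iterated extension. We apply this device also to the translates of a non-invariant ideal, so that it gives information about global actions. The number of extensions is then unbounded, and stable rank can grow in extensions. We therefore keep track of the following condition, which does not deteriorate. It combines Rieffel's stable rank with his connected stable rank.

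\begin{defintro}
A \ca\ $B$ has the \emph{$m$-completion property} if the first columns of the matrices in the identity component of $\GL_m(\wt B)$ are dense in $\wt B^m$.
\end{defintro}

The main result of Section~5 (Theorem~\ref{thm:minimal}) solves the simple case.

\begin{thmintro}\label{intro:minimal}
Let $\alpha$ be a global or partial action of a finite group $G$ on a \ca\ $A$ with no nontrivial invariant ideals. Then $\sr(A\rtimes_\alpha G)\leq\sr(A)$. In particular, if $A$ is simple and has stable rank one, then $A\rtimes_\alpha G$ has stable rank one.
\end{thmintro}

Without simplicity, the answer to Blackadar's question is negative; see Example~\ref{eg:AF}.

\begin{thmintro}\label{intro:AF}
There is an action of $\Z_2$ on a unital AF-algebra whose crossed product has stable rank two.
\end{thmintro}

Finally, we show in Theorem~\ref{thm:general} that no larger increase can occur. For partial actions, it was shown in \cite[Section~6]{AGG} that finiteness of the stable rank is preserved.

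\begin{thmintro}\label{intro:general}
Let $\alpha$ be a global or partial action of a finite group $G$ on a \ca\ $A$. Then $\sr(A\rtimes_\alpha G)\leq \sr(A)+1$.
\end{thmintro}

By Theorem~\ref{intro:AF}, this bound is attained when $\sr(A)=1$. We do not know whether it is attained for larger values of $\sr(A)$.

Three further ideas are borrowed. The use of small corners to improve stable range estimates goes back to Warfield \cite{War} and Blackadar \cite{Bla83}, and underlies \cite{JOPT}; our left ideals replace the projections used there. The reduction of stable rank one to a statement about zero divisors is due to R{\o}rdam \cite{Ror91}. The proof of Lemma~\ref{lma:zerodiv} is a variant of the excision of pure states from \cite{AAP}.

\section{The completion property}

In this section, we study the completion property and show that it can be verified one left ideal at a time. No group actions are involved yet.

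\begin{nota}\label{nota:basic}
For a \ca\ $B$, we write $\wt B$ for the algebra obtained by adjoining a new unit, even if $B$ is unital. Elements of $\wt B^m$ are columns, and $\e$ denotes the column $(1,0,\ldots,0)^t$ of the appropriate length. We write $\GL_m^0(\wt B)$ for the identity component of $\GL_m(\wt B)$. It contains $\GL_m(\C)$ and all elementary matrices. The \emph{stable rank} $\sr(B)$ is the least $s$ such that the left invertible columns are dense in $\wt B^s$.

Stable rank does not increase under passage to ideals, quotients, matrix algebras, finite direct sums or inductive limits; see Sections~4--6 of \cite{Rie83}. We use this without comment.
\end{nota}

\begin{df}
Let $B$ be a \ca\ and let $m\in\N$. We say that $B$ has the \emph{$m$-completion property} if $\GL_m^0(\wt B)\e$ is dense in $\wt B^m$.
\end{df}

Every column with nonzero scalar part is a $\GL_m(\C)$-translate of a column in $\e+B^m$. Hence it suffices to approximate the latter columns, both here and in the definition of stable rank.

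The next proposition is essentially contained in Section~4 of \cite{Rie83}. We include its short proof.

\begin{prop}\label{prop:basic}
Let $B$ be a \ca\ and let $m\in\N$.
\begin{enumerate}
\item If $B$ has the $m$-completion property, then $\sr(B)\leq m$.
\item If $\sr(B)\leq m$, then $B$ has the $(m+1)$-completion property.
\item If an ideal $J$ and the quotient $B/J$ have the $m$-completion property, then so does $B$.
\item If $B$ is the closure of an increasing union of ideals with the $m$-completion property, then $B$ has it as well.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (4) are immediate.

(2). After a small perturbation, the first $m$ entries of a column in $\wt B^{m+1}$ form a left invertible column. Elementary row operations then turn the last entry into $1$ and the other entries into $0$. The resulting column belongs to $\GL_{m+1}(\C)\e$.

(3). Let $\pi$ denote the unitized quotient map, let $\xi\in\wt B^m$ and let $\ep>0$. Choose $U\in\GL_m^0(\wt{B/J})$ with $\|\pi(\xi)-U\e\|<\ep$. Lift $U$ to $V\in\GL_m^0(\wt B)$, and choose $\xi'\in\wt B^m$ with $\pi(\xi')=U\e$ and $\|\xi-\xi'\|<\ep$. Then $V^{-1}\xi'$ belongs to $\e+J^m$, and hence to the closure of $\GL_m^0(\wt J)\e$. Thus $\xi'$ is in the closure of $\GL_m^0(\wt B)\e$.
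\end{proof}

\begin{df}\label{df:negl}
Let $B$ be a \ca, let $R$ be a closed left ideal in $B$, and let $m\in\N$. Set
\[\Omega_m(R)=\overline{\GL_m^0(\wt B)\e+R^m}\subseteq\wt B^m.\]
A left ideal $L$ in $B$ is \emph{$(m,R)$-negligible} if $\e+L^m\subseteq\Omega_m(R)$.
\end{df}

Note that $R$ is $(m,R)$-negligible. Also, $B$ is $(m,\{0\})$-negligible if and only if it has the $m$-completion property. The following lemma is the reason for working with completable columns instead of left invertible ones.

\begin{lma}\label{lma:sum}
In the context of Definition~\ref{df:negl}, the closed linear span of any family of $(m,R)$-negligible left ideals is $(m,R)$-negligible.
\end{lma}
\begin{proof}
The closed set $\Omega=\Omega_m(R)$ is invariant under left multiplication by $\GL_m^0(\wt B)$ and under translation by $R^m$. Let $L$ be negligible. For $U\in\GL_m^0(\wt B)$, $r\in R^m$ and $y\in L^m$, we have $U^{-1}y\in L^m$, and therefore
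\[U\e+r+y=U(\e+U^{-1}y)+r\in\Omega.\]
It follows that $\Omega+L^m\subseteq\Omega$. By induction, finite sums of negligible left ideals are negligible. The result follows since $\Omega$ is closed.
\end{proof}

The stable rank of the coefficient algebra will enter through the next lemma, which is a relative of the Whitehead lemma.

\begin{lma}\label{lma:complete}
Let $A$ be a $C^*$-subalgebra of a \ca\ $B$, let $s\in\N$ satisfy $\sr(A)\leq s$, and let $C$ be a hereditary subalgebra of $A$. Let $q\in C_+$ and $v\in(1+C)\cap\GL_1^0(\wt A)$ satisfy $qvq=0$. Given $a\in A^s$ and $\ep>0$, there is $U\in\GL_s^0(\wt A)$ such that
\begin{enumerate}
\item $U\e-\e\in(\overline{AC})^s$;
\item $\|U\e z-az\|\leq\ep\|z\|$ for all $z\in B$ with $qz=z$.
\end{enumerate}
\end{lma}
\begin{proof}
Set $w=(a-\e)q$, so that $(\e+w)z=az$ whenever $qz=z$. Since $\sr(A)\leq s$, there are arbitrarily small $\delta\in\wt A^s$ such that $\e+w+\delta$ is left invertible. The matrix $T=1+\delta\e^*$ is close to $1$ and satisfies $T\e=\e+\delta$. Hence
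\[\eta=T^{-1}(\e+w+\delta)=\e+T^{-1}w\]
is left invertible, and we may assume that $\|\eta-(\e+w)\|<\ep$. Write $\eta=\e+yq$ with $y\in\wt A^s$, and choose a row $\ell$ over $\wt A$ with $\ell\eta=1$.

The formula $\theta(x)=1+\eta(x-1)\ell$ defines a continuous group homomorphism $\theta\colon\GL_1(\wt A)\to\GL_s(\wt A)$, which satisfies $\theta(x)\eta=\eta x$. Set
\[U=\theta(v^{-1})\,\mathrm{diag}(v,1,\ldots,1)\in\GL_s^0(\wt A).\]
Then
\[U\e=\theta(v^{-1})(\eta v-yqv)=\eta-\theta(v^{-1})yqv.\]
Since $q$ and $qv$ belong to $C$, this proves (1). If $qz=z$, then $qvz=qvqz=0$. Thus $U\e z=\eta z$, and (2) follows.
\end{proof}

\section{Reduction to stabilizers}

In this section, we use the decomposition from \cite{AGG} to find, inside any partial action of a finite group, a piece that is governed by a global action which cannot be decomposed any further.

Let $\alpha=((A_g)_{g\in G},(\alpha_g)_{g\in G})$ be a partial action of a finite group $G$ on a \ca\ $A$. As in \cite{AGG}, we write $\mathcal T_n(G)$ for the set of $n$-element subsets of $G$ containing $1$. For $\tau\in\mathcal T_n(G)$, we set
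\[A_\tau=\bigcap_{g\in\tau}A_g\qquad\mbox{and}\qquad H_\tau=\{h\in G\colon h\tau=\tau\}.\]
Then $\alpha_g(A_\tau)=A_{g\tau}$ whenever $g^{-1}\in\tau$, so $H_\tau$ acts globally on $A_\tau$. One says that $\alpha$ has the \emph{$n$-decomposition property} if the ideals $A_\tau$, for $\tau\in\mathcal T_n(G)$, span $A$ and satisfy $A_\tau\cap A_g=\{0\}$ for $g\notin\tau$.

\begin{thm}[{\cite[Theorem~5.1]{AGG}}]\label{thm:AGG}
Suppose that $\alpha$ has the $n$-decomposition property. Let $\tau\in\mathcal T_n(G)$, and write $\tau=H_\tau x_1\sqcup\cdots\sqcup H_\tau x_k$. Then $\bigoplus_{j=1}^kA_{x_j^{-1}\tau}$ is an invariant ideal, and its crossed product is isomorphic to $M_k(A_\tau\rtimes H_\tau)$.
\end{thm}

For an ideal $I$ in $A$, we write $\langle I\rangle$ for the smallest $G$-invariant ideal containing it.

\begin{prop}\label{prop:reduction}
Let $G$ be a finite group, let $A$ be a nonzero \ca, and let $\alpha$ be a partial action of $G$ on $A$. Then there are a nonzero ideal $I$ in $A$, a subgroup $H$ of $G$ acting globally on $I$ via $\alpha$, and $k\in\N$, such that:
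\begin{enumerate}
\item every $H$-invariant ideal $J$ in $I$ satisfies $\langle J\rangle\cap I=J$ and
\[\langle J\rangle\rtimes_\alpha G\cong M_k(J\rtimes_\alpha H);\]
\item every nonzero ideal in $I$ contains a nonzero $H$-invariant ideal.
\end{enumerate}
\end{prop}
\begin{proof}
Call a pair $(I,H)$ as in the statement \emph{admissible} if it satisfies (1) for some $k$.

\textbf{Claim:} \emph{admissible pairs exist.} As in the proof of Theorem~6.1 of \cite{AGG}, let $n$ be the largest number such that $A_\tau\neq\{0\}$ for some $\tau\in\mathcal T_n(G)$, and fix such a $\tau$. By maximality, we have $A_\sigma\cap A_g=\{0\}$ for all $\sigma\in\mathcal T_n(G)$ and $g\notin\sigma$. Write $\tau=\bigsqcup_{j=1}^kH_\tau x_j$, and let $J$ be an $H_\tau$-invariant ideal in $A_\tau$.

The ideals $\alpha_{x_j^{-1}}(J)\subseteq A_{x_j^{-1}\tau}$ are pairwise orthogonal. The $j$-th one is orthogonal to the domain of $\alpha_g$ unless $g=x_i^{-1}hx_j$ for some $i$ and some $h\in H_\tau$, in which case $\alpha_g$ maps it onto the $i$-th one. Their sum is therefore $\langle J\rangle$. It has the $n$-decomposition property, and its intersection with $A_\tau$ is $J$. By Theorem~\ref{thm:AGG}, the pair $(A_\tau,H_\tau)$ is admissible.

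\textbf{Claim:} \emph{an admissible pair $(I,H)$ with $|H|$ minimal satisfies (2).} Suppose that a nonzero ideal $I_0$ in $I$ contains no nonzero $H$-invariant ideal. For $\sigma\subseteq H$, set $I_\sigma=\bigcap_{g\in\sigma}\alpha_g(I_0)$. Choose $\sigma$ of largest cardinality with $1\in\sigma$ and $I_\sigma\neq\{0\}$. Then $\sigma\neq H$, so $H_\sigma\subseteq\sigma$ is a proper subgroup of $H$. It acts globally on $I_\sigma$. For $g\in H\setminus H_\sigma$, maximality gives
\[I_\sigma\cap\alpha_g(I_\sigma)=I_{\sigma\cup g\sigma}=\{0\}.\]

Let $J$ be an $H_\sigma$-invariant ideal in $I_\sigma$. Then $J'=\bigoplus_{g\in H/H_\sigma}\alpha_g(J)$ is an $H$-invariant ideal in $I$, with $\langle J'\rangle=\langle J\rangle$ and $J'\cap I_\sigma=J$. The units of the summands of $J'$ are equivalent projections in $M(J'\rtimes H)$ that add up to $1$, and the corner of the first one is $J\rtimes H_\sigma$. Thus
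\[J'\rtimes H\cong M_{[H:H_\sigma]}(J\rtimes H_\sigma).\]
Applying (1) to $J'$, we deduce that $(I_\sigma,H_\sigma)$ is admissible. This contradicts the minimality of $|H|$.
\end{proof}

\section{Left ideals in crossed products}

In this section, we produce enough negligible left ideals in the crossed product of an algebra whose irreducible representations are large. All actions in this section are global. We write $u_g\in M(A\rtimes_\alpha G)$, for $g\in G$, for the canonical unitaries.

We use Kadison's transitivity theorem in the following form \cite[2.8.3]{Dix}. Given finitely many pairwise inequivalent irreducible representations of $A$, a finite-dimensional subspace in each, and an operator on each of these subspaces, some element of $A$ acts on the subspaces as prescribed. This element may be chosen self-adjoint if the operators are self-adjoint, and it may be chosen to be a unitary in $1+A$ if they are unitary. Recall also that inequivalent irreducible representations which do not vanish on a hereditary subalgebra restrict to inequivalent irreducible representations of it, on the essential subspaces.

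The point of the following lemma is that a left ideal of the crossed product is generated by one element as a module over $A$.

\begin{lma}\label{lma:local}
Let $G$ be a finite group, let $A$ be a \ca, let $\alpha$ be an action of $G$ on $A$, and set $B=A\rtimes_\alpha G$. Let $C$ be a hereditary subalgebra of $A$ such that $\dim\overline{\pi(C)\Hi_\pi}\geq 2|G|$ for every irreducible representation $\pi$ of $A$. For every pure state $\varphi$ on $A$, there are
\[d\in A_+,\qquad q\in C_+,\qquad v\in(1+C)\cap\GL_1^0(\wt A),\qquad z\in B\]
such that $\varphi(d)=1$, $qvq=0$, $qz=z$ and $\overline{Az}=\overline{Bd}$.
\end{lma}
\begin{proof}
Let $\pi$ be the direct sum of one representative of each equivalence class of GNS representations of the pure states $\varphi\circ\alpha_g^{-1}$, for $g\in G$. We drop $\pi$ from the notation. For $g\in G$, let $\xi_g$ be a unit vector, in one of the summands, which implements $\varphi\circ\alpha_g^{-1}$. By assumption, there is an orthonormal family $(\eta_g,\eta_g')_{g\in G}$ in the essential subspace of $C$, with $\eta_g$ and $\eta'_g$ in the same summand as $\xi_g$.

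We first construct $q$ and $v$. By transitivity, there are $h=h^*\in C$ and $y\in C$ with
\[h\eta_g=\eta_g,\qquad h\eta_g'=-\eta_g',\qquad y\eta_g=\eta_g',\qquad y^*\eta_g'=\eta_g\]
for all $g\in G$. (For $y$, prescribe the real and imaginary parts.) Then $x=h_-yh_+$ satisfies $x^2=0$ and $x^*x\eta_g=\eta_g$. Choose continuous functions $f_1,f_2\geq 0$ on $[0,\infty)$ such that $f_1(0)=0$, $f_1(\lambda)=\lambda^{-1/2}$ for $\lambda\geq1/4$, $f_2=0$ on $[0,1/4]$, and $f_2=1$ on $[1/2,\infty)$. Define elements of $C$ by
\[t=xf_1(x^*x),\qquad q=f_2(x^*x),\qquad q_0=(2x^*x-1)_+.\]
Then $t^2=0$, $t^*tq=q$, $qq_0=q_0$ and $q_0\eta_g=\eta_g$. Moreover, $t^*q=t^*t^*tq=0$. The element $v=(1-t^*)(1+t)$ belongs to $(1+C)\cap\GL_1^0(\wt A)$, and
\[vq=q+tq-t^*q-t^*tq=tq.\]
Hence $qvq=(t^*q)^*q=0$.

We now construct $d$ and $z$. Choose a self-adjoint $h'\in A$ for which the vectors $\eta_g$ are eigenvectors with distinct nonzero eigenvalues. Functional calculus applied to $q_0h'q_0$ gives pairwise orthogonal positive contractions $c_g\in A$ with $qc_g=c_g$ and $c_g\eta_g=\eta_g$. Choose unitaries $y_g\in\wt A$ with $y_g\xi_g=\eta_g$, and set $s_g=c_gy_g$. Each $s_g$ is a contraction with $\|s_g\xi_g\|=1$. Thus
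\[b=\sum_{g\in G}\alpha_g^{-1}(1-s_g^*s_g)\]
is a positive element of $\wt A$ with scalar part $|G|$ and $\varphi(b)=0$. It follows that $d=(1-2b)_+$ belongs to $A$ and satisfies $\varphi(d)=1$. For $g\in G$, we have
\[d^2\geq d\,\alpha_g^{-1}(s_g^*s_g)\,d\geq d(1-b)d\geq\tfrac12d^2.\]
The element $x_g=s_g\alpha_g(d)$ therefore generates the same closed left ideal of $A$ as $\alpha_g(d)$. Set
\[z=\sum_{g\in G}x_gu_g=\sum_{g\in G}s_gu_gd\in Bd.\]
Then $qz=z$. Since the $c_g$ are orthogonal, we have $x_g^*z=x_g^*x_gu_g$. Hence $\overline{Az}$ contains $A\alpha_g(d)u_g=Au_gd$ for all $g\in G$. We conclude that $\overline{Az}=\overline{Bd}$.
\end{proof}

Every proper closed left ideal of $A$ is annihilated by a pure state \cite[2.9.5]{Dix}. Consequently, as $\varphi$ varies, the elements $d$ in Lemma~\ref{lma:local} generate $A$ as a closed left ideal. Since $B=\overline{BA}$, the left ideals $\overline{Bd}$ span a dense subspace of $B$.

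\begin{prop}\label{prop:large}
Let $G$ be a finite group, let $A$ be a \ca\ with $\sr(A)\leq s$, and let $\alpha$ be an action of $G$ on $A$. Suppose that every irreducible representation of $A$ has dimension at least $2|G|$. Then $A\rtimes_\alpha G$ has the $(s+1)$-completion property.
\end{prop}
\begin{proof}
Set $B=A\rtimes_\alpha G$, and let $d,q,v,z$ be as in Lemma~\ref{lma:local} for $C=A$ and some pure state. By Lemma~\ref{lma:sum} and the comments above, it suffices to show that $\overline{Az}$ is $(s+1,\{0\})$-negligible.

Let $a_0\in A$ and $a\in A^s$. By Lemma~\ref{lma:complete}, the column $az$ is approximated by columns $U\e z$ with $U\in\GL_s^0(\wt A)$. Moreover,
\[\begin{pmatrix}1+a_0z\\U\e z\end{pmatrix}=
\begin{pmatrix}1&0\\0&U\end{pmatrix}
\begin{pmatrix}1&a_0\e^*\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\e z&1\end{pmatrix}
\begin{pmatrix}1\\0\end{pmatrix},\]
and the three square matrices belong to $\GL_{s+1}^0(\wt B)$. Hence $\e+(Az)^{s+1}$ is contained in $\Omega_{s+1}(\{0\})$, as desired.
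\end{proof}

For simple algebras, the additional coordinate can be replaced by an arbitrary nonzero hereditary subalgebra. We call a \ca\ \emph{elementary} if it is isomorphic to the compact operators on some Hilbert space.

\begin{prop}\label{prop:simple}
Let $G$ be a finite group, let $A$ be a simple non-elementary \ca\ with $\sr(A)\leq s$, let $\alpha$ be an action of $G$ on $A$, and set $B=A\rtimes_\alpha G$. For every nonzero $c\in A_+$, we have $\e+B^s\subseteq\Omega_s(\overline{Bc})$.
\end{prop}
\begin{proof}
Set $R=\overline{Bc}$. Choose nonzero positive contractions $c_1,c_2\in\overline{cAc}$ with $c_1c_2=c_2$, and set $C=\overline{c_2Ac_2}$. Irreducible representations of $A$ are faithful, and their images contain no nonzero compact operators. Hence Lemma~\ref{lma:local} applies to $C$. Let $d,q,v,z$ be as in its conclusion, and set $z'=z(1-c_1)$. Then
\[qz'=z',\qquad z'q=0,\qquad \overline{Az'}=\overline{Bd(1-c_1)}.\]
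In particular $(z')^2=0$, so $1+z'$ belongs to $\GL_1^0(\wt B)$.

We claim that the left ideal $\overline{Az'}$ is $(s,R)$-negligible. Let $a\in A^s$ and $\ep>0$, and let $U$ be as in Lemma~\ref{lma:complete}. Then $r=U\e-\e$ belongs to $R^s$, and
\[U\,\mathrm{diag}(1+z',1,\ldots,1)\,\e-r=\e+U\e z'.\]
The left-hand side belongs to $\Omega_s(R)$, and the right-hand side is within $\ep\|z'\|$ of $\e+az'$. This proves the claim.

Letting the pure state vary and using Lemma~\ref{lma:sum}, we deduce that $B(1-c_1)$ is $(s,R)$-negligible. So is $Bc_1\subseteq R$, and these two left ideals span $B$. One more application of Lemma~\ref{lma:sum} finishes the proof.
\end{proof}

\section{Minimal actions}

In this section, we answer Blackadar's question. We begin by showing that some assumption on the ideal structure is necessary, even for AF-algebras.

\begin{eg}\label{eg:AF}
There are a unital AF-algebra $A$ and an action $\alpha$ of $\Z_2$ on $A$ such that $\sr(A\rtimes_\alpha\Z_2)=2$.
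\end{eg}
\begin{proof}
Let $X=\varprojlim\Z/2^k\Z$, and let $D=C(X)\rtimes\Z$ be the crossed product by translation, with canonical unitary $w$. This is the simple Bunce--Deddens algebra of type $2^\infty$. Let $\sigma$ be the order-two automorphism of $D$ given by $\sigma(w)=w^*$ and $\sigma(f)(x)=f(-x)$ for $f\in C(X)$. Then $D\rtimes_\sigma\Z_2$ is an AF-algebra by a theorem of Kumjian \cite{Kum}; see also \cite{BEK}.

Let $T$ be the \ca\ of operators on $\ell^2(\N)$ generated by the unilateral shift and the multiplication operators by $f|_\N$, for $f\in C(X)$. It contains the compact operators $\K$. The generators of $T/\K$ satisfy the relations of $D$. Since $D$ is simple, we obtain a surjection $\pi\colon T\to D$ with kernel $\K$. Set
\[E=\{(a,b)\in T\oplus T\colon\pi(b)=\sigma(\pi(a))\},\]
and define an action $\gamma$ of $\Z_2$ on $E$ by $(a,b)\mapsto(b,a)$. The map $(a,b)\mapsto\pi(a)$ is an equivariant surjection onto $(D,\sigma)$. Its kernel is $\K\oplus\K$, with the two summands exchanged. Thus $A=E\rtimes_\gamma\Z_2$ fits into an extension
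\[0\to M_2(\K)\to A\to D\rtimes_\sigma\Z_2\to0.\]
Extensions of AF-algebras are AF \cite{Bro}, so $A$ is a unital AF-algebra.

Let $\alpha$ be the dual action. By Takai duality, $A\rtimes_\alpha\Z_2\cong M_2(E)$. This algebra maps onto $M_2(T)$, which contains a non-unitary isometry. Hence its stable rank is not one. It is at most two by \cite[Theorem~2.4]{JOPT}.
\end{proof}

In the example, the obstruction is a zero divisor whose kernel lies in a proper ideal. In a simple quotient of the crossed product, on the other hand, every approximate kernel can be moved onto an element of $A$. Homomorphisms are extended to unitizations without change of notation.

\begin{lma}\label{lma:zerodiv}
Let $G$ be a finite group, let $A$ be a simple non-elementary \ca, let $\alpha$ be a global action of $G$ on $A$, and let $\kappa\colon A\rtimes_\alpha G\to D$ be a surjection onto a nonzero simple \ca. Let $y\in1+D$ be positive and not invertible, and let $0<\ep<1$. Then there are a unitary $u\in1+D$ and nonzero positive contractions $c,c'\in A$ such that
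\[c'c=c\qquad\mbox{and}\qquad\|\kappa(c')u^*yu\kappa(c')\|\leq\ep.\]
\end{lma}
\begin{proof}
The restriction of $\kappa$ to $A$ is nonzero and thus injective, so $D$ is not elementary. Fix a pure state $\varphi$ on $A$, extend it to $\wt A$, and set $N=\{a\in\wt A\colon\varphi(a^*a)=0\}$. Since $\varphi$ is pure, we have $\ker\varphi=N+N^*$ \cite[2.9.1]{Dix}. Hence $\varphi$ is the only state on $\wt A$ vanishing on the positive elements of $N$. For a nondegenerate representation $\rho$ of $D$, set
\[W_\rho=\{\zeta\in\Hi_\rho\colon\rho(\kappa(N))\zeta=0\}.\]
The unit vectors in $W_\rho$ are those that implement $\varphi$ on $A$, and $\dim W_\rho$ is the multiplicity of the GNS representation $\pi_\varphi$ in the restriction of $\rho\circ\kappa$ to $A$.

\textbf{Claim:} \emph{up to equivalence, only finitely many irreducible representations $\rho$ of $D$ have $W_\rho\neq\{0\}$, and each $W_\rho$ is finite dimensional.} Let $\rho_1,\ldots,\rho_k$ be pairwise inequivalent irreducible representations, and let $\zeta_j\in W_{\rho_j}$ be nonzero. Then $\zeta=(\zeta_1,\ldots,\zeta_k)$ is cyclic for $\rho=\bigoplus_j\rho_j$, which we regard as a representation of $A\rtimes_\alpha G$. Since $\zeta\in W_\rho$, the subspace $\Hi_0=\overline{\rho(A)\zeta}$ is irreducible under $A$. The same holds for the subspaces $\rho(u_g)\Hi_0$, for $g\in G$, and together these span a dense subspace of $\Hi_\rho$. Thus $\rho|_A$ is a direct sum of at most $|G|$ irreducible representations. It follows that $\sum_j\dim W_{\rho_j}\leq|G|$, and the claim is proved.

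\textbf{Claim:} \emph{there is a unitary $u\in1+D$ such that $\psi(u^*yu)\leq\ep/2$ for every state $\psi$ on $\wt D$ with $\psi\circ\kappa|_{\wt A}=\varphi$.} The element $(\ep/2-y)_+$ is nonzero and belongs to $D$, so it has infinite rank in every irreducible representation $\rho$ of $D$. Hence the spectral subspace of $\rho(y)$ for $[0,\ep/2]$ is infinite dimensional. By the previous claim and transitivity, there is a unitary $u\in1+D$ such that $\rho(u)$ maps $W_\rho$ into this subspace for every irreducible $\rho$. The desired inequality then holds for all pure states $\psi$ with $\psi\circ\kappa|_{\wt A}=\varphi$. Since $\varphi$ is pure, the states in the claim form a closed face of the state space. The claim thus follows from the Krein--Milman theorem.

Let $S$ be the compact set of states $\psi$ on $\wt D$ with $\psi(u^*yu)\geq\ep$. No element of $S$ restricts to $\varphi$, so each of them is nonzero on the image of some positive element of $N$. By compactness, there is $b\in\wt A_+$ with $\varphi(b)=0$ and $\psi(\kappa(b))>1$ for all $\psi\in S$. The character $\wt D\to\C$ belongs to $S$, so the scalar part of $b$ is greater than $1$.

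Let $f\colon[0,\infty)\to[0,1]$ be continuous, with $f=1$ on $[0,1/2]$ and $f=0$ on $[1,\infty)$. Then $c'=f(b)$ and $c=(1-2b)_+$ belong to $A$, and they satisfy $c'c=c$ and $\varphi(c)=1$. Represent $\wt D$ faithfully on a Hilbert space. A unit vector $\zeta$ in the range of $\kappa(c')$ satisfies $\langle\kappa(b)\zeta,\zeta\rangle\leq1$, so its vector state is not in $S$. Therefore $\kappa(c')u^*yu\kappa(c')\leq\ep\kappa(c')^2$, which finishes the proof.
\end{proof}

We can now prove Theorem~\ref{intro:minimal}.

\begin{thm}\label{thm:minimal}
Let $G$ be a finite group, let $A$ be a \ca, and let $\alpha$ be a partial action of $G$ on $A$ with no nontrivial invariant ideals. Then
\[\sr(A\rtimes_\alpha G)\leq\sr(A).\]
\end{thm}
\begin{proof}
We may assume that $A$ is nonzero and that $s=\sr(A)$ is finite. Let $I$, $H$ and $k$ be as in Proposition~\ref{prop:reduction}. Every nonzero $H$-invariant ideal $J$ in $I$ satisfies $\langle J\rangle=A$, and hence $J=\langle J\rangle\cap I=I$. By part~(2) of that proposition, $I$ is simple. Moreover, $A\rtimes_\alpha G\cong M_k(I\rtimes_\alpha H)$ and $\sr(I)\leq s$. We may therefore assume that $A$ is simple and that $\alpha$ is global.

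If $A$ is elementary, then $\alpha$ is implemented by a projective representation. In this case $A\rtimes_\alpha G$ is the tensor product of $A$ with a twisted group algebra of $G$, and it has stable rank one. Assume from now on that $A$ is not elementary. The crossed product of a simple \ca\ by a finite group is a finite direct sum of simple \ca s \cite[Theorem~3.1]{Rie80}. Let $D$ be one of the summands, and let $\kappa$ be the projection onto it. It suffices to show that $\sr(D)\leq s$.

Let $\xi\in\e+D^s$ be a column which is not left invertible, and let $0<\ep<1$. Lemma~\ref{lma:zerodiv}, applied to $y=\xi^*\xi$, gives $u$, $c$ and $c'$ with
\[\|\xi u\kappa(c')\|\leq\ep^{1/2}.\]
Apply Proposition~\ref{prop:simple} to a lift of $\xi u\in\e+D^s$. We obtain $U\in\GL_s^0(\wt D)$ and $r\in(\overline{D\kappa(c)})^s$ with $\|\xi u-U\e-r\|<\ep$. Since $r(1-\kappa(c'))=0$, multiplying on the right by $1-\kappa(c')$ gives
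\[\|\xi-U\e(1-\kappa(c'))u^*\|<\ep+\ep^{1/2}.\]
For every $\lambda>0$, the column $U\e(1+\lambda-\kappa(c'))u^*$ is left invertible. Letting first $\lambda$ and then $\ep$ tend to zero, we conclude that $\xi$ is a limit of left invertible columns, as desired.
\end{proof}

\begin{cor}
Let $A$ be a simple \ca, let $G$ be a discrete group, and let $\alpha$ be a global action of $G$ on $A$.
\begin{enumerate}
\item If $G$ is locally finite and $\sr(A)=1$, then $\sr(A\rtimes_\alpha G)=1$.
\item If $G$ is finite and $\sr(A)=1$, then $\sr(A^G)=1$.
\item If $G$ is finite and abelian, then $\sr(A)=1$ if and only if $\sr(A\rtimes_\alpha G)=1$.
\end{enumerate}
Moreover, if $N$ is a normal subgroup of finite index in a discrete group $\Gamma$, and $C^*_r(N)$ is simple and has stable rank one, then $C^*_r(\Gamma)$ has stable rank one.
\end{cor}
\begin{proof}
Recall that stable rank one passes to hereditary subalgebras.

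(1). The crossed product is the inductive limit of the crossed products by the finite subgroups of $G$.

(2). The fixed point algebra is isomorphic to a corner of the crossed product.

(3). The dual action has no nontrivial invariant ideals, and its crossed product is $M_{|G|}(A)$. Apply Theorem~\ref{thm:minimal} to both actions.

For the last assertion, set $k=[\Gamma:N]$. The algebra $C^*_r(\Gamma)$ is a twisted crossed product of $C^*_r(N)$ by $\Gamma/N$. By the stabilization trick \cite[Theorem~3.4]{PR}, the algebra $M_k(C^*_r(\Gamma))$ is an ordinary crossed product of $M_k(C^*_r(N))$ by $\Gamma/N$. Thus Theorem~\ref{thm:minimal} applies.
\end{proof}

\section{Arbitrary partial actions of finite groups}

In this final section, we prove Theorem~\ref{intro:general} by writing the crossed product as a transfinite iterated extension of algebras with the completion property. The following lemma provides the successive ideals.

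\begin{lma}\label{lma:step}
Let $G$ be a finite group, let $A$ be a nonzero \ca\ with $\sr(A)\leq s$, and let $\alpha$ be a partial action of $G$ on $A$. Then there is a nonzero invariant ideal in $A$ whose crossed product has the $(s+1)$-completion property.
\end{lma}
\begin{proof}
Let $I$, $H$ and $k$ be as in Proposition~\ref{prop:reduction}. It suffices to find a nonzero $H$-invariant ideal $J$ in $I$ such that
\[M_k(J\rtimes_\alpha H)\cong M_k(J)\rtimes H\]
has the $(s+1)$-completion property. Note that $\sr(M_k(J))\leq s$ for every ideal $J$ in $I$.

Let $J_0$ be the intersection of the kernels of the irreducible representations of $I$ of dimension less than $2|H|$, with $J_0=I$ if there are none. This ideal is $H$-invariant, and its irreducible representations have dimension at least $2|H|$. If $J_0\neq\{0\}$, then we may take $J=J_0$ by Proposition~\ref{prop:large}.

Assume that $J_0=\{0\}$. Then the dimensions of the irreducible representations of $I$ are bounded \cite[3.6.3]{Dix}; let $p$ be the largest one. The intersection of the kernels of those of dimension less than $p$ is a nonzero, $H$-invariant, $p$-homogeneous ideal. Its spectrum $X$ is locally compact and Hausdorff, and the ideal is the section algebra of a locally trivial $M_p$-bundle over $X$ \cite[Theorem~3.2]{Fel}.

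The induced action of $H$ on $X$ is trivial. Indeed, a point moved by $h\in H$ would have an open neighborhood disjoint from its translate by $h$. The corresponding ideal would then contain no nonzero $H$-invariant ideal, contrary to part~(2) of Proposition~\ref{prop:reduction}.

Every nonempty open set $Y\subseteq X$ therefore determines a nonzero $H$-invariant ideal $J$. For small $Y$, we have $J\cong C_0(Y,M_p)$, and each $\alpha_h$ is given by a continuous map $Y\to\mathrm{PU}(p)$. After shrinking $Y$, these maps lift to continuous maps $v_h\colon Y\to\mathrm{SU}(p)$, with $v_1=1$. Then $v_gv_h=\omega(g,h)v_{gh}$, where each $\omega(g,h)$ is a continuous function with values in the $p$-th roots of unity. Shrinking $Y$ once more, we may assume that these functions are constant.

The unitaries $v_h^*u_h\in M(J\rtimes_\alpha H)$ commute with $J$ and form a projective representation of $H$ with cocycle $\overline\omega$. Hence
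\[J\rtimes_\alpha H\cong J\otimes C^*(H,\overline\omega),\]
which is a finite direct sum of matrix algebras over $J$. Thus $\sr(M_k(J\rtimes_\alpha H))\leq s$, and the result follows from part~(2) of Proposition~\ref{prop:basic}.
\end{proof}

\begin{thm}\label{thm:general}
Let $G$ be a finite group, let $A$ be a \ca\ with $\sr(A)\leq s$, and let $\alpha$ be a partial action of $G$ on $A$. Then $A\rtimes_\alpha G$ has the $(s+1)$-completion property. In particular,
\[\sr(A\rtimes_\alpha G)\leq\sr(A)+1.\]
\end{thm}
\begin{proof}
By part~(4) of Proposition~\ref{prop:basic} and Zorn's lemma, there is an invariant ideal $J$ in $A$ which is maximal among those whose crossed product has the $(s+1)$-completion property. Suppose that $J\neq A$. Since $\sr(A/J)\leq s$, Lemma~\ref{lma:step} gives an invariant ideal $J'\supsetneq J$ such that $(J'/J)\rtimes G$ has the $(s+1)$-completion property. The sequence
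\[0\to J\rtimes G\to J'\rtimes G\to(J'/J)\rtimes G\to0\]
is exact \cite[Theorem~22.9]{Exe}. By part~(3) of Proposition~\ref{prop:basic}, the algebra $J'\rtimes G$ has the $(s+1)$-completion property, contradicting the maximality of $J$. Thus $J=A$. The last assertion follows from part~(1) of Proposition~\ref{prop:basic}.
\end{proof}

Since the estimate does not involve the order of the group, it passes to inductive limits over finite subgroups. We obtain the following.

\begin{cor}
Let $G$ be a locally finite discrete group, let $A$ be a \ca, and let $\alpha$ be a partial action of $G$ on $A$. Then $\sr(A\rtimes_\alpha G)\leq\sr(A)+1$. In particular, every crossed product of an AF-algebra by a locally finite group has stable rank at most two.
\end{cor}

\end{document}
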